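\documentclass[onecolumn,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PR}{\mathrm{PR}}

\begin{document}
\title{On Key Agreement from Time-Ordered\\ No-Signaling Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alice and Bob each use a single untrusted device $n$ times in succession, and try to agree on a secret key by public discussion. It is assumed only that no signal passes between the laboratories or from the future to the past. Whether this can be done with noisy devices has been an open problem, since the known attacks that apply to every hash function have an advantage that vanishes with $n$. We show that if the devices have maximal correlation less than one and their inputs are announced, then an eavesdropper can guess any chosen bit-valued function of the outputs with an advantage independent of $n$. This rules out privacy amplification, and every key agreement protocol that announces its inputs, at every positive noise level. We then use hypercontractivity to treat protocols with secret inputs. For unbiased binary boxes of maximal correlation at most $3/4$, which include all quantum isotropic CHSH boxes, no protocol yields more than $O(\log n)$ key bits.
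\end{abstract}

\section{Introduction}

Barrett, Hardy and Kent \cite{BHK} discovered that the secrecy of a key can be derived from a Bell violation and the impossibility of signaling, with no appeal to quantum theory. Real devices are noisy, so each raw bit is only partly secret, and a key must be hashed out of many of them. Whether this step of \emph{privacy amplification} works depends on which signals are excluded.

\begin{itemize}
\item Suppose that each raw bit comes from its own pair of devices, and that all $2n$ devices are isolated from one another. Then noise can be tolerated, as shown by Masanes \cite{Masanes}, by H\"anggi, Renner and Wolf \cite{HRW10}, and by Masanes et al.\ \cite{MRCWB}.
\item Suppose that the laboratories are isolated, but that signals may travel freely inside each. Then privacy amplification is impossible \cite{HRW13}. The attack lets early outputs depend on later inputs. It was adapted to some further constraints in \cite{AHT}.
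\end{itemize}

The case that arises in practice lies between these two. Each party reuses one device, which may remember the past but cannot foresee its inputs. Such devices are called \emph{time-ordered no-signaling}. They permit secure key agreement if the noise tends to zero with the security parameter \cite{BCK}, or if the eavesdropper is assumed to obey quantum theory \cite{VV}. For a fixed noise level and no quantum assumption, Arnon-Friedman and Ta-Shma \cite{AT} showed that the eavesdropper can guess any hash of the outputs with advantage $\Omega(1/n)$. Salwey and Wolf \cite{SW} gave stronger attacks, derived from classical attacks on deterministic extraction. To our knowledge the best bounds valid for all hash functions still tend to zero with $n$, which leaves open whether privacy amplification is possible. We settle this question in the negative.

Our approach comes from the work of Kamath and Anantharam \cite{KA} on non-interactive simulation. They prove impossibility for any number of samples from properties of one sample, using maximal correlation as Witsenhausen did \cite{Wit}, and hypercontractivity where maximal correlation does not suffice. Beigi and Gohari \cite{BG} showed that these two measures also constrain wirings of no-signaling boxes. Here we use them to construct attacks.

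We now define the problem. All alphabets are finite. A \emph{box} is a conditional law $P(a,b|x,y)$ whose marginals $P(a|x)$ and $P(b|y)$ do not depend on the other party's input. We write $a^i=(a_1,\dots,a_i)$, and $P^n$ for $n$ independent copies of $P$.

\begin{definition}
A real function $R(a^n,b^n|x^n,y^n)$ is \emph{time-ordered} if, for each $0\le i<n$, the sum of $R$ over $a_{i+1},\dots,a_n$ does not depend on $x_{i+1},\dots,x_n$, and the sum of $R$ over $b_{i+1},\dots,b_n$ does not depend on $y_{i+1},\dots,y_n$. An \emph{attack} on $P^n$ is a family of decompositions
\[
P^n=\sum_e R_{z,e}
\]
into nonnegative time-ordered functions. Here $z$ is the setting chosen by the eavesdropper, Eve, and $e$ is her outcome.
\end{definition}

Under an attack Alice and Bob see exactly the honest statistics $P^n$, so no test can detect it.

In a \emph{protocol} the parties have independent private randomness. They use their devices $n$ times each, with adaptively chosen inputs, and may exchange authenticated public messages at any stage. The transcript $\tau$ records whether they accept. They output keys $K,K'\in\{0,1\}^m$, $m\geq 1$, which take a default value if they do not accept. Multiplying the probabilities of successive steps shows that, with time-ordered devices $R$, an execution has probability
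\begin{equation}\label{eq:product}
u_{\tau,k}(x^n,a^n)\,v_{\tau,k'}(y^n,b^n)\,R(a^n,b^n|x^n,y^n),
\end{equation}
where $u,v\ge0$ depend only on the protocol. This is the only property of protocols that we use. Put $u_\tau=\sum_k u_{\tau,k}$ and $v_\tau=\sum_k v_{\tau,k}$. Replacing $R$ by $R_{z,e}$ gives the joint probability with Eve's outcome. The protocol \emph{announces its inputs} if $\tau$ determines $x^n$ and $y^n$.

\begin{definition}
For a protocol run on $P^n$, let $\alpha$ be the probability of acceptance, and $\epsilon$ the probability of accepting with $K\ne K'$. Its \emph{insecurity} $\Delta$ is the supremum over attacks of
\begin{equation}\label{eq:Delta}
\frac12\sum_{\tau\text{ accepting}}\ \sum_k\ \max_z\sum_e\bigl|\Pr(\tau,K=k,e|z)-2^{-m}\Pr(\tau,e|z)\bigr|.
\end{equation}
\end{definition}

This is the composable criterion used in \cite{Masanes,HRW10}. A useful protocol has $\alpha$ near $1$ and $\epsilon,\Delta$ near $0$.

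Two examples show where the difficulties lie. Both use the isotropic CHSH box
\[
\PR_\eta(a,b|x,y)=\tfrac14\bigl(1+\eta(-1)^{xy}ab\bigr),\qquad a,b\in\{\pm1\},\quad x,y\in\{0,1\},
\]
which for $0\le\eta\le 1$ is nonlocal when $\eta>1/2$ and quantum when $\eta\le1/\sqrt2$.

\subsection{Example 1}
Let the key be the parity $a_1\cdots a_n$. With probability $1-\eta$ a round of $\PR_\eta$ is pure noise, and Alice's device can then bias its output without affecting Bob. If it does so in the last round, it can fix the parity to a value known to Eve, who gains advantage $1-\eta$. Biasing outputs in this way is the mechanism of \cite{AT,SW}. For a general hash function no single round has much effect. Eve must spread her bias over many rounds, while keeping her posterior probabilities in $[0,1]$ along every path. We will see that this is possible whenever the maximal correlation is below one.

\subsection{Example 2}
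In the CHSH protocol of Ac\'{\i}n, Gisin and Masanes \cite{AGM}, Bob keeps his inputs secret. One can also imagine protocols in which the key is a function of the inputs. An attack tailored to known inputs is then of no use. We exploit instead the messages needed for agreement. Hypercontractivity shows that a long key must become predictable at a time when the transcript still strongly constrains the remaining outputs. The devices can leak the key by obeying or disobeying those constraints.

\medskip
Section~\ref{sec:tools} prepares the two tools. Section~\ref{sec:main} contains the main results, Theorem~\ref{thm:public} for announced inputs and Theorem~\ref{thm:secret} for arbitrary protocols. Section~\ref{sec:open} lists the cases they leave open. Two one-round calculations are in the Appendix.

\section{Main Tools: Maximal Correlation and Hypercontractivity}\label{sec:tools}

Logarithms are natural, and outputs of zero marginal probability are ignored.

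\subsection{Maximal Correlation}

The maximal correlation of $(A,B)$ is the norm of the operator $\phi\mapsto\E[\phi(A)|B]$ on mean-zero functions in $L^2$. Following \cite{BG}, let $\rho=\rho_m(P)$ be its largest value over the input pairs of $P$. We have $\rho<1$ exactly when, for every input pair, the outputs have no nonconstant common function \cite{Wit}. In particular $\rho<1$ if $P$ has full support, and $\rho_m(\PR_\eta)=\eta$.

Suppose $\rho<1$. Let $s$ be the size of the larger input alphabet, and $p$ the smallest positive value among the marginals $P(a|x)$ and $P(b|y)$. Put
\begin{equation}\label{eq:delta}
\Gamma=\frac{s}{p(1-\rho^2)},\qquad \delta=\frac1{2400\,\Gamma}.
\end{equation}

For an input $x$, define a random tuple $H=(A,(B_y)_y)$ as follows. Draw $A\sim P(a|x)$. Given $A$, draw the $B_y\sim P(b|A,x,y)$ independently, one for each input $y$ of Bob. Then $(A,B_y)\sim P(a,b|x,y)$ for every $y$. The next lemma says that any perturbation of Alice's marginal can be hidden from all of Bob's inputs at once.

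\begin{lemma}\label{lem:hide}
For each mean-zero $\phi(A)$ there is a function $\xi(H)$ with
\[
\E[\xi|A]=\phi(A),\qquad \E[\xi|B_y]=0\ \text{ for all }y,\qquad
|\xi|\le2\Gamma\|\phi\|_2,\qquad \E[\xi^2|A]\le\Gamma\|\phi\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $T_y\phi=\E[\phi(A)|B_y]$ on mean-zero functions, so that $\|T_y\|\le\rho$ and $T_y^*\psi=\E[\psi(B_y)|A]$. Set
\[
\psi_y=(I-T_yT_y^*)^{-1}T_y\phi,\qquad
\xi=\phi(A)-\sum_y\bigl(\psi_y(B_y)-(T_y^*\psi_y)(A)\bigr).
\]
Given $A$, the terms of the sum are independent with mean zero. Hence $\E[\xi|A]=\phi(A)$ and $\E[\xi|B_y]=T_y\phi-(I-T_yT_y^*)\psi_y=0$.

Since $\|\psi_y\|_2\le\rho\|\phi\|_2/(1-\rho^2)$ and $\|\cdot\|_\infty\le p^{-1/2}\|\cdot\|_2$, we have
\[
|\xi|\le p^{-1/2}\Bigl(1+\frac{2s\rho}{1-\rho^2}\Bigr)\|\phi\|_2\le2\Gamma\|\phi\|_2 .
\]
Finally,
\[
\E\xi^2=\|\phi\|_2^2+\sum_y\langle\psi_y,T_y\phi\rangle\le\Bigl(1+\frac{s\rho^2}{1-\rho^2}\Bigr)\|\phi\|_2^2\le\frac{s}{1-\rho^2}\|\phi\|_2^2,
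\]
and $\E[\xi^2|A]\le\E\xi^2/p$.
\end{proof}

\subsection{Hypercontractivity}

Let $A,B\in\{\pm1\}$ be uniform with $\E AB=\sigma\eta$, where $\sigma=\pm1$ and $0\le\eta\le1$. The Bonami--Beckner inequality \cite{Bonami,Beckner}, in the two-function form used in \cite{KA}, states that
\begin{equation}\label{eq:hc}
\E f(A)g(B)\le\|f(A)\|_{1+\eta}\,\|g(B)\|_{1+\eta}.
\end{equation}
It tensorizes under adaptive use. The following is a special case of the result of \cite{BG}.

\begin{lemma}\label{lem:tensor}
Suppose that round $i$ uses the box $\frac14(1+\eta\sigma_i(x,y)ab)$, where $\sigma_i(x,y)=\pm1$. Suppose that each party draws each input privately, from a law depending on that party's own past inputs and outputs. Then, for nonnegative $F(X^n,A^n)$ and $G(Y^n,B^n)$,
\[
\E\bigl[(FG)^{1/(1+\eta)}\bigr]\le(\E F\cdot\E G)^{1/(1+\eta)}.
\]
\end{lemma}

\begin{proof}
Condition on the first $n-1$ rounds. Apply \eqref{eq:hc} to $(A_n,B_n)$, and then Jensen's inequality to each of the independent inputs $X_n,Y_n$. This replaces $F$ and $G$ by their averages over the last round, each of which is a function of one party's past. Now induct on $n$.
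\end{proof}

We need a second consequence of \eqref{eq:hc}. For $\mu\in[-1,1]$, let $h(\mu)$ be $\operatorname{artanh}\mu$ truncated to $[-3,3]$, and put $\theta(\mu)=1.01\,h(\mu)$.

\begin{lemma}\label{lem:round}
Let $\eta=3/4$, let $\mu,\mu'\in[-1,1]$, and write $\theta=\theta(\mu)$, $\theta'=\theta(\mu')$. Then
\[
\E\Bigl[\bigl((1+\mu A)(1+\mu'B)\bigr)^{1.01}\,e^{-\theta(A-\eta\sigma B)-\theta'(B-\eta\sigma A)}\Bigr]\le e^{-(\theta^2+\theta'^2)/2000}.
\]
\end{lemma}

The proof is in Appendix~\ref{app:round}. It rests on the inequality $\eta^2(1+\eta)<1$. The factor $1+\eta$ is the exponent in \eqref{eq:hc}, and $\eta^2$ is the slope of the hypercontractivity ribbon of $(A,B)$ \cite{AG,KA}.

\section{Main Results}\label{sec:main}

\subsection{Protocols that announce their inputs}

Our first result says that time ordering places no restriction on what Eve can learn at known inputs, apart from a constant factor.

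\begin{theorem}\label{thm:public}
Let $\rho_m(P)<1$, and let $\delta$ be as in \eqref{eq:delta}. For every $n$, all inputs $\bar x^n,\bar y^n$ and every function $F(a^n,b^n)\in[-1,1]$, there is a time-ordered $R$ such that $|R|\le P^n$ at all inputs and
\[
R(a^n,b^n|\bar x^n,\bar y^n)=\delta\,F(a^n,b^n)\,P^n(a^n,b^n|\bar x^n,\bar y^n).
\]
\end{theorem}

\begin{corollary}\label{cor:public}
Let $\rho_m(P)<1$.
\begin{itemize}
\item[(a)] For every $n$, all inputs and every $\pm1$-valued function of the outputs, there is an attack whose outcome equals that function with probability $(1+\delta)/2$.
\item[(b)] Every protocol on $P^n$ that announces its inputs satisfies $\Delta\ge\frac\delta2(\alpha-2\epsilon)$.
\end{itemize}
\end{corollary}

\begin{remark}
For $\PR_\eta$ we get $\delta=(1-\eta^2)/9600$, and this order in $1-\eta$ cannot be improved. Indeed, in any box with $\pm1$ outputs,
\[
\bigl|\E[A|x]-(-1)^{xy}\E[B|y]\bigr|\le1-(-1)^{xy}\E[AB|x,y].
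\]
Adding the four inequalities bounds $2|\E[A|x]|$ by $4$ minus the CHSH value. Averaging over Eve's outcome, we see that she can guess $a_1$ with probability at most $\frac12(1+2(1-\eta))$.
\end{remark}

The proof equips the devices with a hidden number $W\in[-1,1]$, which Eve will read. Given the outputs so far, $W$ will have one of the densities
\[
\nu_u(w)=\tfrac12\bigl(1+3\delta uw+\delta u^2(3w^2-1)\bigr),\qquad w\in[-1,1],\quad u\in[-1,1].
\]
The mean of $\nu_u$ is $\delta u$. The point of the next lemma is that a round carries this family into itself exactly, so nothing is lost as $n$ grows. It is proved from Lemma~\ref{lem:hide} in Appendix~\ref{app:step}.

\begin{lemma}\label{lem:step}
Fix $x$, and let $g(A)\in[-1,1]$ have mean $u$. Let $W\sim\nu_u$ be independent of $H$. There is a Markov kernel producing $W'\in[-1,1]$ from $(W,H)$ such that
\begin{itemize}
\item[(i)] the law of $W'$ given $A=a$ is $\nu_{g(a)}$;
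\item[(ii)] $\E[W'|W,B_y]=W$ for every $y$.
\end{itemize}
\end{lemma}

We first treat functions of Alice's outputs. Let $\bar\E$ denote expectation under $P^n$ at the inputs $\bar x^n,\bar y^n$. For a function $G(a^n)$, define
\[
\Phi_G(a^n|x^n)=\delta\,\bar\E[G|A^i=a^i]\prod_{j=1}^nP(a_j|x_j),
\]
where $i$ is the length of the longest common prefix of $x^n$ and $\bar x^n$. For a function $G'(b^n)$, define $\Phi'_{G'}(b^n|y^n)$ in the same way.

\begin{lemma}\label{lem:oneside}
If $|G|\le1$, there is a time-ordered $R_G$ with $|R_G|\le P^n$ and
\[
\sum_{b^n}R_G=\Phi_G,\qquad \sum_{a^n}R_G=\delta\,\bar\E[G]\prod_{j=1}^nP(b_j|y_j).
\]
\end{lemma}

\begin{proof}
Let $G_j=\bar\E[G|A^j]$. Given the inputs, draw independent tuples $H_j$ for the inputs $x_j$. Let the outputs $A_j,B_j$ be the components of $H_j$ for Alice and for Bob's input $y_j$. The outputs have law $P^n$.

Draw $W_0\sim\nu_{G_0}$ independently. While $x^j=\bar x^j$, obtain $W_j$ from $(W_{j-1},H_j)$ by Lemma~\ref{lem:step}, with $g=G_j(A^{j-1},\cdot)$. By induction, $W_j$ has law $\nu_{G_j}$ given $A^j$. From Alice's first deviation from $\bar x^n$ onwards, put $W_j=W_{j-1}$. Define
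\[
R_G(a^n,b^n|x^n,y^n)=\E\bigl[W_n\one\{A^n=a^n,\ B^n=b^n\}\bigr].
\]
Then $|R_G|\le P^n$, and $\sum_{b^n}R_G=\Phi_G$ because $\nu_u$ has mean $\delta u$.

The construction of $(W_j,H_j)_{j\le n}$ does not involve $y^n$. So the sum of $R_G$ over $b_{i+1},\dots,b_n$ does not depend on $y_{i+1},\dots,y_n$.

For Alice's condition, let $j>i$. By (ii) and the independence of the rounds, $W_j-W_{j-1}$ has mean zero given $(A^i,B^n)$. Therefore
\[
\sum_{a_{i+1},\dots,a_n}R_G=\E\bigl[W_i\one\{A^i=a^i,\ B^i=b^i\}\bigr]\prod_{j>i}P(b_j|y_j),
\]
which does not depend on $x_{i+1},\dots,x_n$. The case $i=0$ is the second marginal formula.
\end{proof}

Exchanging the parties gives a function $R'_{G'}$ for each $G'(b^n)$ with $|G'|\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:public}]
Let $G=\bar\E[F|A^n]$ and $G'=\bar\E[F|B^n]$. We construct $R=R[F]$ by induction on $n$, with the additional property
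\begin{equation}\label{eq:marg}
\sum_{b^n}R=\Phi_G,\qquad\sum_{a^n}R=\Phi'_{G'}.
\end{equation}
For $n=0$ take $R=\delta F$. For $n\ge1$, let $F_{a_1,b_1}$ be $F$ with the first pair of outputs fixed, and put
\[
R[F]=\begin{cases}
P(a_1,b_1|\bar x_1,\bar y_1)\,R[F_{a_1,b_1}] & \text{if }x_1=\bar x_1,\ y_1=\bar y_1,\\
R_G & \text{if }y_1\ne\bar y_1,\\
R'_{G'} & \text{if }x_1\ne\bar x_1,\ y_1=\bar y_1.
\end{cases}
\]
Here $R[F_{a_1,b_1}]$ acts on rounds $2,\dots,n$. The bound $|R|\le P^n$ and the value at $(\bar x^n,\bar y^n)$ follow by induction.

We check \eqref{eq:marg}. In the first case, the inductive formula for Alice's marginal contains $\bar\E[F|A^i=a^i,B_1=b_1]$ with $i\ge1$. Summing over $b_1$ turns this into $\bar\E[F|A^i=a^i]=\bar\E[G|A^i=a^i]$, as required. Bob's marginal is handled in the same way. In the second case, Bob's common prefix is empty, so $\Phi'_{G'}=\delta\,\bar\E[F]\prod_jP(b_j|y_j)$, and \eqref{eq:marg} is Lemma~\ref{lem:oneside}. The third case is symmetric.

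It remains to check that $R$ is time-ordered. The conditions with $i=0$ follow from \eqref{eq:marg}. For $i\ge1$, changing inputs after round $i$ does not change which of the three cases applies. Within each case the condition holds, by induction or by Lemma~\ref{lem:oneside}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:public}]
The functions $R_e=\frac12(P^n+eR)$, $e=\pm1$, are nonnegative and time-ordered, and sum to $P^n$. At the given inputs, Eve's outcome has conditional mean $\delta F$ given the outputs. This proves (a).

For (b), let $J,J'\in\{\pm1\}$ encode the first bits of $K,K'$. Put $\kappa=\E[J|\tau,A^n,B^n]$ and $\kappa'=\E[J'|\tau,A^n,B^n]$. By \eqref{eq:product}, $J$ and $J'$ are independent given $(\tau,A^n,B^n)$. So they differ with conditional probability $(1-\kappa\kappa')/2\ge(1-|\kappa|)/2$, and
\[
\E\bigl[|\kappa|\,\one\{\text{accept}\}\bigr]\ge\alpha-2\epsilon .
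\]
After seeing $\tau$, Eve uses the decomposition for the announced inputs and for $F=\operatorname{sign}\kappa$. Her outcome $e$ satisfies $\E[Je\,\one\{\text{accept}\}]\ge\delta(\alpha-2\epsilon)$. This expectation would vanish for an independent uniform key, so it is at most $2\Delta$.
\end{proof}

\subsection{Protocols with secret inputs}

Our second result places no restriction on the protocol.

\begin{theorem}\label{thm:secret}
For every $\gamma>0$ there is a constant $C$ with the following property. Let
\[
P(a,b|x,y)=\tfrac14(1+c_{xy}ab),\qquad a,b\in\{\pm1\},\qquad \rho_m(P)=\max_{x,y}|c_{xy}|\le\tfrac34,
\]
with any finite input alphabets. Then every protocol on $P^n$ with key length $m\ge C\log(2n)$ satisfies
\[
\Delta\ge\alpha-\epsilon-\gamma .
\]
\end{theorem}

\begin{remark}
The theorem covers $\PR_\eta$ up to CHSH value $3$, and hence every quantum isotropic box, including the one at Tsirelson's bound. It is a strong converse: the key capacity is zero even if $\Delta$ is only required to stay bounded away from $\alpha-\epsilon$. Against attacks that treat the rounds independently, quantum isotropic boxes do give a positive rate \cite{AGM}.
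\end{remark}

We set up some notation for the proof. Fix $\eta=3/4$ and $0<\gamma\le1/8000$. It suffices to prove the bound with $10\gamma$ in place of $\gamma$.

\emph{The devices.} Realize round $i$ as follows, independently of the other rounds. Draw a table of signs $\sigma_i(x,y)$ with means $c_{xy}/\eta$, and an independent bit $S_i$ with $\Pr(S_i=1)=1-\eta$. If $S_i=1$, the outputs are independent and uniform. If $S_i=0$, then $A_i$ is uniform and $B_i=\sigma_i(X_i,Y_i)A_i$. This reproduces $P$.

In Lemmas~\ref{lem:agree} and~\ref{lem:leak} we condition on all the tables, and write $\sigma_i$ for $\sigma_i(X_i,Y_i)$. Round $i$ is then the box $\frac14(1+\eta\sigma_iab)$. Given also the inputs, outputs and transcript, the $S_i$ are independent by \eqref{eq:product}, with means $(1-\eta)/(1+\eta\sigma_iA_iB_i)$. So under this conditioning,
\begin{equation}\label{eq:score}
(1+\eta)S_iA_i\ \text{ has mean }\ A_i-\eta\sigma_iB_i,\qquad
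(1+\eta)S_iB_i\ \text{ has mean }\ B_i-\eta\sigma_iA_i .
\end{equation}

\emph{The transcript.} For each $\tau$, define
\[
U_{i,k}(x^i,a^i)=2^{-(n-i)}\sum_{x_{i+1},\dots,x_n}\ \sum_{a_{i+1},\dots,a_n}u_{\tau,k}(x^n,a^n),\qquad
U_i=\sum_kU_{i,k},\qquad \pi_i(k)=\frac{U_{i,k}}{U_i}.
\]
Since $U_{i-1}=\frac12\sum_{x_i,a_i}U_i$, we may write
\[
U_i=U_{i-1}\,q_i(x_i)\,(1+\mu_ia_i).
\]
Here $q_i$ is a probability law depending on $(\tau,x^{i-1},a^{i-1})$, and $\mu_i\in[-1,1]$ depends on $(\tau,x^i,a^{i-1})$. Where these are undefined, take $\pi_i=0$, $\mu_i=0$ and $q_i$ arbitrary. Define $V_i,\pi_i',q_i',\mu_i'$ from $v$ in the same way. Put
\[
L_t=\prod_{i>t}(1+\mu_iA_i)(1+\mu_i'B_i).
\]
Informally, $\pi_t$ is a prediction of the key from the transcript and Alice's first $t$ rounds, and $L_t$ measures how strongly the transcript constrains the later outputs.

For fixed $t$, let $\E_t$ denote expectation over rounds $t+1,\dots,n$ when the inputs are drawn from $q_i,q_i'$ and fed to the boxes. By \eqref{eq:product}, every function $\Psi$ of $\tau$ and the inputs and outputs satisfies
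\begin{equation}\label{eq:change}
\E\Psi=\sum_{\tau,x^t,y^t,a^t,b^t}\omega_t\;\E_t[L_t\Psi],\qquad
\omega_t=U_tV_t\prod_{i\le t}\frac{1+\eta\sigma_ia_ib_i}{4}.
\end{equation}
The weights $\omega_t$ sum to one. Indeed, they are the probabilities of $(\tau,x^t,y^t,a^t,b^t)$ when the protocol is run on devices whose outputs after round $t$ are independent and uniform.

The first lemma says that the parties are unlikely to agree on a key that is still unpredictable unless $L_t$ is large. Hypercontractivity was used to limit agreement on long strings by Bogdanov and Mossel \cite{BM}.

\begin{lemma}\label{lem:agree}
For $0\le t\le n$ and $0<\zeta<1$,
\[
\Pr\Bigl(K=K',\ \ \min\{\pi_t(K),\pi_t'(K)\}<\zeta,\ \ L_t\le\zeta^{-1/12}\Bigr)\le\zeta^{1/28}.
\]
\end{lemma}

\begin{proof}
Put $F_k=\pi_n(k)\prod_{i>t}(1+\mu_iA_i)$ and $G_k=\pi'_n(k)\prod_{i>t}(1+\mu'_iB_i)$. Then $\E_tF_k=\pi_t(k)$, $\E_tG_k=\pi_t'(k)$ and $F_kG_k\le L_t$. By \eqref{eq:product} and \eqref{eq:change}, the probability is the $\omega_t$-average of
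\[
\sum_{k:\ \min\{\pi_t(k),\pi_t'(k)\}<\zeta}\E_t\bigl[F_kG_k\one\{L_t\le\zeta^{-1/12}\}\bigr].
\]
On the indicated event, $F_kG_k\le\zeta^{-1/28}(F_kG_k)^{4/7}$. By Lemma~\ref{lem:tensor}, each term is at most
\[
\zeta^{-1/28}\bigl(\pi_t(k)\pi_t'(k)\bigr)^{4/7}\le\zeta^{-1/28}\zeta^{1/14}\sqrt{\pi_t(k)\pi_t'(k)} .
\]
Sum over $k$ and use the Cauchy--Schwarz inequality.
\end{proof}

The second lemma says that a large $L_t$ can be detected in the noisy rounds, on one side or the other. Write $\theta_i=\theta(\mu_i)$ and $\theta_i'=\theta(\mu_i')$, and put
\[
D_i=\gamma(1+\eta)\theta_iS_iA_i,\qquad D'_i=\gamma(1+\eta)\theta'_iS_iB_i,\qquad
\Lambda_{t,j}=\prod_{t<i\le j}(1+D_i),\qquad \Lambda'_{t,j}=\prod_{t<i\le j}(1+D'_i).
\]
Note that $|D_i|,|D_i'|\le6\gamma$.

\begin{lemma}\label{lem:leak}
For $0\le t\le n$, we have $\E\bigl[L_t^{\gamma/100}/(\Lambda_{t,n}\Lambda'_{t,n})\bigr]\le1$.
\end{lemma}

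\begin{proof}
Let
\[
N=\sum_{i>t}\bigl[\theta_i(A_i-\eta\sigma_iB_i)+\theta_i'(B_i-\eta\sigma_iA_i)\bigr],\qquad
Q=\sum_{i>t}(\theta_i^2+\theta_i'^2).
\]
Applying Lemma~\ref{lem:round} to rounds $n,n-1,\dots,t+1$ in turn gives $\E_t[L_t^{1.01}e^{-N+Q/2000}]\le1$. So by \eqref{eq:change},
\begin{equation}\label{eq:super}
\E\bigl[L_t^{1/100}e^{-N+Q/2000}\bigr]\le1 .
\end{equation}

Now condition on the inputs, outputs and transcript. Since $\log(1+d)\ge d-d^2$ for $|d|\le1/2$,
\[
\log(\Lambda_{t,n}\Lambda'_{t,n})\ge\sum_{i>t}(D_i+D_i')-\gamma^2(1+\eta)^2Q .
\]
By \eqref{eq:score}, the sum on the right has conditional mean $\gamma N$. Its terms are conditionally independent, and the $i$th lies in an interval of length at most $\gamma(1+\eta)(|\theta_i|+|\theta_i'|)$. Hoeffding's lemma therefore bounds the conditional mean of $1/(\Lambda_{t,n}\Lambda'_{t,n})$ by
\[
\exp\bigl(-\gamma N+\tfrac54\gamma^2(1+\eta)^2Q\bigr)\le\exp(-\gamma N+4\gamma^2Q)\le\bigl(e^{-N+Q/2000}\bigr)^{\gamma}.
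\]
The lemma follows from \eqref{eq:super} and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:secret}]
Let $\zeta=2^{-m/2}$. Eve has one setting for each pair $(\tau,k)$, with outcomes $0$ and $1$. We specify it by the conditional probability $M_{\tau,k}$ of outcome $1$ given the inputs, the outputs and $S^n$.

\emph{The attack.} If $\pi_0(k)\ge\zeta$, put $M_{\tau,k}=1$. Otherwise, define
\[
Z_j=1+\frac1n\sum_{t=1}^j\one\{\pi_t(k)\ge\zeta\}\,(\Lambda_{t,j}-1),\qquad 0\le j\le n .
\]
Then $Z_j\ge\frac1n\sum_{t=1}^j\one\{\pi_t(k)\ge\zeta\}\Lambda_{t,j}\ge0$. The increment $Z_j-Z_{j-1}$ is $S_jA_j$ times a function of $(S^{j-1},A^{j-1},X^j)$, and its absolute value is at most $6\gamma Z_{j-1}$. Stop $Z$ when it first reaches $1/\gamma$ or more. Let $M_A\in[0,1]$ be the final value of the stopped process, multiplied by $\gamma/(1+6\gamma)$. Define $M_B$ likewise from $\pi'$ and $\Lambda'$, and put
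\[
M_{\tau,k}=M_A+M_B-M_AM_B\in[\max\{M_A,M_B\},\,1].
\]

For fixed inputs, set $R_1=\E[M_{\tau,k}\one\{A^n=a^n,B^n=b^n\}]$ and $R_0=P^n-R_1$. Both are nonnegative. We check that they are time-ordered. Given $(S^n,B^n,A^{j-1})$, the variable $S_jA_j$ has mean zero. Also $M_{\tau,k}$ is affine in $M_A$, with coefficients depending only on $(S^n,B^n,y^n)$. So in the sum of $R_1$ over $a_{i+1},\dots,a_n$, we may replace $M_A$ by its value at time $i$. What remains is the expectation of a function of $(S^n,A^i,B^n,x^i,y^n)$, which does not depend on $x_{i+1},\dots,x_n$. Bob's condition is symmetric.

Let $\tilde K$ be a uniform key, independent of everything else. With these settings, the differences in \eqref{eq:Delta} sum to zero over $(k,e)$ for each $\tau$. Hence
\begin{equation}\label{eq:gap}
\Delta\ge\E\bigl[M_{\tau,K}\one\{\text{accept}\}\bigr]-\E\bigl[M_{\tau,\tilde K}\one\{\text{accept}\}\bigr].
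\end{equation}

\emph{The uniform key.} For each $t$, at most $1/\zeta$ keys have $\pi_t(k)\ge\zeta$, and the same holds for $\pi_t'$. So, except with probability $2(n+1)\zeta$, the key $\tilde K$ is never among them. In that case both processes are constant and $M_{\tau,\tilde K}\le2\gamma$. The second term of \eqref{eq:gap} is thus at most $2\gamma+2(n+1)\zeta$.

\emph{The real key.} By Lemmas~\ref{lem:agree} and~\ref{lem:leak}, Markov's inequality and a union bound over $t$, the following all hold with probability at least $\alpha-\epsilon-\gamma-(n+1)\zeta^{1/28}$:
\begin{itemize}
\item the parties accept and $K=K'$;
\item $L_t>\zeta^{-1/12}$ for every $t$ with $\min\{\pi_t(K),\pi_t'(K)\}<\zeta$;
\item $\Lambda_{t,n}\Lambda'_{t,n}\ge\gamma L_t^{\gamma/100}/(n+1)$ for every $t$.
\end{itemize}
On this event, let $T$ be the first time at which both $\pi_T(K)\ge\zeta$ and $\pi_T'(K)\ge\zeta$. It exists because $L_n=1$. If $T=0$, then $M_{\tau,K}=1$. Otherwise $L_T\ge L_{T-1}/4>2^{m/24}/4$. For $m\ge C\log(2n)$, with $C$ large enough in terms of $\gamma$, this gives
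\[
\Lambda_{T,n}\Lambda'_{T,n}\ge\frac{\gamma}{n+1}\Bigl(\frac{2^{m/24}}4\Bigr)^{\gamma/100}\ge\Bigl(\frac n\gamma\Bigr)^2 .
\]
So one of the two processes reaches $1/\gamma$, and $M_{\tau,K}\ge1-6\gamma$.

Enlarging $C$ so that $(n+1)(\zeta^{1/28}+2\zeta)\le\gamma$, we obtain $\Delta\ge\alpha-\epsilon-10\gamma$ from \eqref{eq:gap}.
\end{proof}

\section{Remaining Cases}\label{sec:open}

The attacks satisfy all the time-ordering conditions. They therefore also apply under weaker assumptions, for instance when the devices may communicate between rounds.

Corollary~\ref{cor:public} is a complete answer for protocols that announce their inputs: it covers every box of full support, every key length and any public discussion. Eve's setting there depends only on the transcript. For secret inputs our answer is partial. Theorem~\ref{thm:secret} uses the freedom in \eqref{eq:Delta} to let the setting depend on the key being tested. It does not exclude keys of length $O(\log n)$, and it does not cover boxes with maximal correlation above $3/4$ or with other output distributions. We do not know whether secret inputs can give security in those cases.

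\appendices

\section{Proof of Lemma~\ref{lem:round}}\label{app:round}

Write $h=h(\mu)$ and $\ell(h)=\log\cosh h$. We first claim that
\begin{equation}\label{eq:envelope}
1+\mu a\le e^{ha-0.998\,\ell(h)},\qquad a=\pm1 .
\end{equation}
If $|\mu|\le\tanh3$, the left side equals $e^{ha-\ell(h)}$. Otherwise $|h|=3$ and $1-|\mu|\le2e^{-6}$, so the left side is at most $e^{ha-(3-\log2)}$. Since $3-\log2>2.306>0.998\,\ell(3)$, the claim follows.

The function $t\mapsto\ell(\sqrt t)$ is concave and vanishes at $0$. Hence $\ell(rh)\le r^2\ell(h)$ for $r\ge1$, and $\ell(h)\ge h^2\ell(3)/9\ge h^2/4$ for $|h|\le3$.

Let $h'=h(\mu')$. By \eqref{eq:envelope}, the expectation in the lemma is at most
\[
e^{-1.01\cdot0.998\,(\ell(h)+\ell(h'))}\ \E\bigl[e^{\eta\sigma\theta'A}\,e^{\eta\sigma\theta B}\bigr].
\]
Apply \eqref{eq:hc}, and note that
\[
\log\|e^{\eta\sigma\theta B}\|_{1+\eta}=\frac{\ell(1.01\,\eta(1+\eta)h)}{1+\eta}\le1.01^2\,\eta^2(1+\eta)\,\ell(h)=1.01^2\cdot\frac{63}{64}\,\ell(h).
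\]
The terms involving $h$ therefore contribute at most
\[
1.01\Bigl(1.01\cdot\frac{63}{64}-0.998\Bigr)\ell(h)\le-0.0038\,\ell(h)\le-\frac{\theta^2}{2000}
\]
to the logarithm. The terms involving $h'$ are bounded in the same way. \hfill$\square$

\section{Proof of Lemma~\ref{lem:step}}\label{app:step}

We use Strassen's theorem \cite{Strassen}: if probability measures $\nu,\nu'$ on $[-1,1]$ satisfy $\int\chi\,d\nu\le\int\chi\,d\nu'$ for all continuous convex $\chi$, then some mean-preserving Markov kernel takes $\nu$ to $\nu'$. By uniform approximation it is enough to test convex $\chi\in C^2$.

Let $\kappa=\operatorname{Var}g(A)\le1$, and put $\phi_1=g-u$ and $\phi_2=g^2-u^2-\kappa$. Both have mean zero, with $\|\phi_1\|_2=\sqrt\kappa$ and $\|\phi_2\|_2\le\|g^2-u^2\|_2\le2\sqrt\kappa$. Let $\xi_1,\xi_2$ be the corresponding functions from Lemma~\ref{lem:hide}. With $\lambda(w)=1-w^2$, define the displacement
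\[
D(w,H)=\frac{\delta\,\lambda(w)\bigl(\frac32\xi_1+w\xi_2\bigr)}{2\nu_u(w)} .
\]
Since $\frac14\le\nu_u\le\frac34$, we have $|D|\le d\,\lambda(w)$, where $d=\delta(3|\xi_1|+2|\xi_2|)$. By Lemma~\ref{lem:hide},
\begin{equation}\label{eq:d}
d\le14\,\delta\Gamma\le\tfrac14,\qquad \E[d^2|A]\le49\,\delta^2\Gamma\kappa .
\end{equation}
In particular $w+D\in[-1,1]$. Also $\E[D|W,B_y]=0$ for every $y$.

It suffices to prove that, for each $a$ and each convex $\chi\in C^2$,
\begin{equation}\label{eq:convex}
\E[\chi(W+D)|A=a]\le\int\chi\,\nu_{g(a)} .
\end{equation}
For then Strassen's kernel, chosen according to $A$ and applied to $W+D$, produces a $W'$ satisfying (i) and (ii).

We expand the left side of \eqref{eq:convex} about $W$. Since $\lambda'=-2w$ and $(w\lambda)'=1-3w^2$, integration by parts gives the first-order term as
\[
\E[\chi'(W)D|A=a]=\frac\delta2\int\chi(w)\bigl(3w\,\phi_1(a)+(3w^2-1)\phi_2(a)\bigr)dw .
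\]
Comparing with the definition of $\nu_{g(a)}$, and using $(\lambda^2)''=4(3w^2-1)$, we get
\begin{equation}\label{eq:slack}
\int\chi\,\nu_{g(a)}-\E[\chi(W)+\chi'(W)D|A=a]=\frac{\delta\kappa}2\int\chi(w)(3w^2-1)\,dw=\frac{\delta\kappa}8\int\chi''\lambda^2 .
\end{equation}

To bound the remainder, fix $H$. If $|t-w|\le d\lambda(w)$, then $|\lambda(t)-\lambda(w)|\le2d\lambda(w)\le\lambda(w)/2$, so $\lambda(w)\le2\lambda(t)$. Taylor's formula with integral remainder gives
\[
\chi(w+D)-\chi(w)-\chi'(w)D\le\int\chi''(t)\,2d\lambda(t)\,\one\{|t-w|\le2d\lambda(t)\}\,dt .
\]
Integrating over $w$ against $\nu_u\le\frac34$ bounds this by $6d^2\int\chi''\lambda^2$. By \eqref{eq:d}, its mean given $A=a$ is at most $294\,\delta^2\Gamma\kappa\int\chi''\lambda^2$. Since $294\,\delta\Gamma<1/8$, this does not exceed \eqref{eq:slack}, and \eqref{eq:convex} follows. \hfill$\square$

\end{document}
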